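\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\inte}{\operatorname{int}}

\title{CAT(0) manifolds and their fundamental groups at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the inverse sequences of groups that occur as fundamental groups at infinity of CAT(0) manifolds of dimension $n\geq 6$. The metrics are not assumed polyhedral, but every such sequence is realized by a CAT(0) cube complex which is an $n$-manifold. The condition we find is necessary for $n\ge5$ and is strictly stronger than the strong perfect semistability obtained by Adiprasito and Funar for polyhedral metrics. As a consequence, their proposed characterization of CAT($-1$) manifolds fails in every dimension $n\geq5$.
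\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}
A CAT(0) manifold of dimension at most four is homeomorphic to Euclidean space \cite{Ro,Th,LNS}. In higher dimensions Davis and Januszkiewicz \cite{DJ} found other examples, answering a question of Gromov, and Ancel and Guilbault \cite{AG} showed that the interior of any compact contractible manifold is one. These examples differ from $\R^n$ by their fundamental group at infinity.

Adiprasito and Funar \cite[Theorem 1]{AF} proved that an $n$-manifold, $n\ge5$, with a complete \emph{polyhedral} CAT(0) metric is pseudo-collarable, has strongly perfectly semistable fundamental group at infinity and has vanishing Chapman--Siebenmann obstruction. For $n\geq6$ they deduced that it is topologically collapsible. They also showed that polyhedral CAT(0) metrics exist exactly on the manifolds with a collapsible triangulation \cite{AF,AF2}, and asked whether their necessary conditions are sufficient \cite[Questions 2 and 3]{AF}. Lytchak, Nagano and Stadler \cite[\S1.2]{LNS} asked again for a characterization, and whether non-polyhedral metrics give further manifolds.

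We remove the polyhedral hypothesis and strengthen the condition on the fundamental group at infinity until it becomes sharp.

\subsection{Ends and collapses}
All metrics are complete and induce the given topology. The fundamental group at infinity $\pi_1(\varepsilon(M))$ is the inverse sequence of fundamental groups of a cofinal sequence of neighborhoods of infinity, up to pro-equivalence. It is \emph{strongly perfectly semistable} if it can be represented by surjections of finitely presented groups whose composites all have as kernel the normal closure of a finitely generated perfect group. In that case it does not depend on the base ray.

An open manifold is \emph{pseudo-collarable} if it is exhausted by compact submanifolds $M_j$ for which $\partial M_j\hookrightarrow M\setminus\inte M_j$ is a homotopy equivalence. The Chapman--Siebenmann obstruction $\tau_\infty(M)$ lies in $\varprojlim^1$ of the Whitehead groups of the neighborhoods of infinity \cite{CS}. A locally finite complex is \emph{collapsible} if it is obtained from a vertex by a sequence of elementary expansions. \emph{Topological collapsibility} also allows mapping cylinders of continuous maps as expansions; see \cite[\S1.5]{AF}.

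\subsection{Admissible sequences}
A group is \emph{locally perfect} if it is generated by its finitely generated perfect subgroups.

\begin{df}\label{adm}
An inverse sequence of groups is \emph{admissible} if it is pro-equivalent to
\[G/N_1\leftarrow G/N_2\leftarrow G/N_3\leftarrow\cdots\]
for a group $G$ with $H_2(G;\Z)=0$ and normal subgroups $G=N_0\supseteq N_1\supseteq\cdots$ such that, for every $i\ge0$:
\begin{enumerate}
\item[(a)] $N_i$ is locally perfect and $G/N_i$ is finitely presented;
\item[(b)] some homomorphism $E_i\to G$, with $E_i$ finitely presented, induces a surjection
\[H_2(E_i;\Z[G/N_i])\to H_2(G;\Z[G/N_i]).\]
\end{enumerate}
\end{df}

The main point is that a single locally perfect group covers all terms of the sequence. Condition (b) is a finiteness condition, which holds for instance when $H_2(N_i;\Z)$ is a finitely generated $\Z[G/N_i]$-module. Thus, if $P_1,P_2,\dots$ are finitely presented superperfect groups, then $(P_1*\dots*P_i)$ and $(P_1\times\dots\times P_i)$ are admissible.

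\subsection{The main results}

\begin{thm}\label{A}
Let $M$ be a topological $n$-manifold, $n\geq5$, with an arbitrary complete CAT(0) metric. Then $\pi_1(\varepsilon(M))$ is admissible, and in particular strongly perfectly semistable. Moreover $\tau_\infty(M)=0$, and if $n\geq6$ then $M$ is pseudo-collarable and topologically collapsible.
\end{thm}

Admissibility is new even for polyhedral metrics, and it cannot be improved.

\begin{thm}\label{B}
Let $n\geq6$. The following are equivalent for an inverse sequence of groups:
\begin{enumerate}
\item it is admissible;
\item it is the fundamental group at infinity of a CAT(0) $n$-manifold;
\item it is the fundamental group at infinity of a CAT(0) cube complex which is a topological $n$-manifold.
\end{enumerate}
\end{thm}

\begin{thm}\label{C}
For every $n\geq5$ there is an open contractible $n$-manifold $M$ which is pseudo-collarable, has strongly perfectly semistable fundamental group at infinity and has $\tau_\infty(M)=0$, but carries no complete CAT(0) metric and has no collapsible triangulation. For $n\geq6$ it is an infinite mapping cylinder of acyclic maps between PL homology spheres.
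\end{thm}

\subsection{Comments and questions}
Question 3 of \cite{AF} proposes that an open contractible manifold is CAT($-1$) if and only if it is pseudo-collarable, perfectly semistable at infinity and has $\tau_\infty=0$. Theorem \ref{C} disproves this for all $n\geq5$. For $n\ge6$ it also answers Question 2 of \cite{AF} in the negative. Theorem \ref{B} answers the two questions of \cite{LNS} at the level of fundamental groups at infinity.

In Theorem \ref{A} the vanishing of $\tau_\infty$ is known, and \cite[\S4.1]{AF} attributes pseudo-collarability for $n\geq6$ to \cite{Gu,GT}. The new ingredient is a closed set $Z\subset M$ of codimension at least four, outside of which $2$-complexes can be pushed to infinity (Theorem \ref{Z}). The group $G$ is $\pi_1(M\setminus Z)$. The proof rests on the structure theory of Lytchak and Nagano \cite{LN1,LN2}.

We do not classify CAT(0) manifolds up to homeomorphism. In dimension five we prove neither the realization statement nor pseudo-collarability for non-polyhedral metrics.

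\begin{ques}
Let $M$ be contractible and pseudo-collarable, with $n\ge6$ and $\tau_\infty(M)=0$. Suppose that it contains a closed set of dimension at most $n-4$ with properties (1) and (2) of Theorem \ref{Z}, for some cofinal sequence of neighborhoods of infinity. Does $M$ have a collapsible triangulation?
\end{ques}

\section{Preliminaries}

\subsection{Perfect groups}\label{groups}
Every finite subset of a locally perfect group lies in a finitely generated perfect subgroup. Locally perfect groups are closed under quotients and under generating subgroups. They are also closed under extensions: lift the generators of a finitely generated perfect subgroup of the quotient, write each lift as a product of commutators in the lifts times an element of the kernel, and adjoin a finitely generated perfect subgroup of the kernel containing these elements.

A surjection from a finitely generated group to a finitely presented one has normally finitely generated kernel. If this kernel is locally perfect, it is therefore the normal closure of a finitely generated perfect group. In particular admissible sequences are strongly perfectly semistable.

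We call a group \emph{balanced perfect} if it is the fundamental group of a finite acyclic $2$-complex. Such a group is superperfect, that is, $H_1=H_2=0$. Every finitely generated perfect group is a quotient of a balanced perfect one: use one relation per generator, expressing it as a product of commutators (Hausmann \cite{Ha}).

A perfect group $P$ has a universal central extension $\widetilde P$, with kernel $H_2(P)$. It is superperfect, and finitely presented if $P$ is. A homomorphism from a perfect group to $P$ lifts to $\widetilde P$ if it vanishes on $H_2$. The lift is unique, and it is onto if the homomorphism is.

\subsection{Thin sets}
A closed subset of an $m$-manifold is \emph{thin} if its topological dimension is at most $m-2$. It is then nowhere dense and separates no connected open set. Recall that a compact set of zero Hausdorff measure $\HH^{k}$ has dimension at most $k-1$.

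\begin{lem}\label{thin}
Let $E$ be thin in a connected manifold $W$.
\begin{enumerate}
\item[(a)] The map $\pi_1(W\setminus E)\to\pi_1(W)$ is onto. Given an open cover of $W$, its kernel is normally generated by the loops that lie in $\Omega\setminus E$ and contract in $\Omega$, for some member $\Omega$ of the cover.
\item[(b)] If each point of $E$ has arbitrarily small open neighborhoods $V$ with $V\setminus E$ simply connected, then any map of a finite $2$-complex to $W$ is a uniform limit of maps to $W\setminus E$.
\end{enumerate}
\end{lem}
\begin{proof}
Subdivide the loop, disc or complex finely and move its $1$-skeleton off $E$. In (a) the boundaries of the triangles are the required loops. In (b) they bound small discs missing $E$.
\end{proof}

\subsection{Homology manifolds and blow-ups}
A \emph{CAT(0) homology manifold} is a proper CAT(0) space $X$ which is a homology manifold without boundary. We use the following facts from \cite[\S5]{LN1} and \cite[\S3]{LN2}. Geodesics in $X$ extend to lines and bounded sets are doubling. If $\dim X=n$, the distance spheres and the spaces of directions $\Sigma_x$ are homology $(n-1)$-manifolds with the homology of a sphere. For $n=3$ they are therefore $2$-spheres.

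A \emph{blow-up at $x$} is a pointed Gromov--Hausdorff limit of $(\lambda_iX,x_i)$, where $x_i\to x$ and $\lambda_i\to\infty$. Blow-ups exist along subsequences and are CAT(0) homology $n$-manifolds. For $x_i=x$ one gets the tangent cone $C(\Sigma_x)$. By a diagonal argument, blow-ups of a blow-up at $x$, and limits of blow-ups at points tending to $x$, are blow-ups at $x$. If $\R^k\times Y$ is a homology $n$-manifold, then $Y$ is a homology $(n-k)$-manifold.

Loops and discs can be \emph{transferred} between Gromov--Hausdorff close balls of CAT(0) spaces, or between close CAT(1) spaces: subdivide finely, move the vertices and fill in by geodesics. The error is bounded by a constant times the Gromov--Hausdorff distance. Transferring there and back changes a loop by a small homotopy.

\begin{lem}\label{split}
Let $(X_i,x_i)\to(X,x)$ be a convergent sequence of CAT(0) homology manifolds, and suppose that the tangent cone at $x$ has a factor $\R^k$. If $\lambda_i\to\infty$, every proper limit $T$ of $(\lambda_iX_i,x_i)$ has a factor $\R^k$.
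\end{lem}
\begin{proof}
Choose points $p_a^\pm\in X$, $1\le a\le k$, whose directions at $x$ are the vectors $\pm e_a$ of the factor $\R^k$, and approximate them in $X_i$. Let $z_i\to x$, and prolong $[p_a^+,z_i]$ by length one to a point $q_i$. Any limit of the $q_i$ has direction $-e_a$ at $x$, since this is the only antipode of $e_a$. Angles are upper semicontinuous, so $\angle_{z_i}(q_i,p_a^-)\to0$ and $\angle_{z_i}(p_a^+,p_a^-)\to\pi$. Semicontinuity also gives $\limsup\angle_{z_i}(p_a^+,p_b^\pm)\le\pi/2$ for $a\ne b$, so these two angles tend to $\pi/2$.

The points $p_a^\pm$ converge to points $\xi_a^\pm\in\partial T$. By semicontinuity again, every point of $T$ lies on a line from $\xi_a^-$ to $\xi_a^+$, so $T$ splits along these lines \cite[II.2.14]{BH}. The angles between $\xi_a^+$ and $\xi_b^\pm$ are at least $\pi/2$ and add up to $\pi$. Hence the $k$ splittings are orthogonal.
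\end{proof}

\subsection{Strainers}
Let $M$ be a CAT(0) $n$-manifold. Lytchak and Nagano define \emph{$(k,\delta)$-strainer maps}, which are certain Lipschitz maps from open subsets of $M$ to $\R^k$, constant if $k=0$. Let $M_{k,\delta}$ be the union of their domains, so that $M_{0,\delta}=M$. We need only the following properties. They hold for $k\le n$ and $\delta\le12\delta_*$, where $\delta_*>0$ depends on $n$.
\begin{enumerate}
\item[(S1)] The sets $M_{k,\delta}$ decrease with $\delta$. Their intersection $M_{k,0}$ consists of the points whose tangent cone has a factor $\R^k$. Its complement has Hausdorff dimension at most $k-1$ \cite[Theorem 1.6 and \S1.3]{LN1}.
\item[(S2)] $M_{k,\delta}\setminus M_{k+1,12\delta}$ is a countable union of compact sets, on each of which some $(k,\delta)$-strainer map is injective \cite[\S1.3 and Theorem 10.5]{LN1}.
\item[(S3)] A $(k,\delta)$-strainer map $F$ is open. Its fibers are homology $(n-k)$-manifolds in which small balls are contractible. Each point has arbitrarily small contractible open neighborhoods $V$ such that $F\colon V\to F(V)$ is a Hurewicz fibration with contractible fibers. Each compact fiber has a neighborhood on which $F$ is a Hurewicz fibration \cite[Theorem 5.1 and Corollary 5.2]{LN2}.
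\item[(S4)] For $a$ in the domain of $F$, the map $(F,d(a,\cdot))$ is a $(k+1,12\delta)$-strainer map on an open set containing a punctured ball about $a$ in the fiber through $a$ \cite[Proposition 9.4]{LN1}.
\end{enumerate}
A \emph{$k$-graph} is a compact set on which some $(k,\delta)$-strainer map with $\delta\le\delta_*$ is defined and injective.

\begin{lem}\label{strata}
The set $M\setminus M_{n-3,0}$ is covered by countably many $k$-graphs with $k\le n-4$. Some open set $M'\supset M_{n-3,0}$ is covered by countably many $k$-graphs with $n-3\le k\le n$.
\end{lem}
\begin{proof}
For $\delta\le\delta_*$ put $O_k=M_{k,12^{k-n}\delta}$. A point outside $O_{n-3}$ lies in $O_k\setminus O_{k+1}$ for some $k\le n-4$. Apply (S2) and let $\delta$ run through a null sequence. For the second claim take $\delta=\delta_*$ and $M'=O_{n-3}$. A point of $M'$ lies in $O_k\setminus O_{k+1}$ with $n-3\le k<n$, or in $O_n$, where strainer maps are locally injective by (S3).
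\end{proof}

\section{Geodesic contractions}

For PL manifolds with polyhedral CAT(0) metrics, the geodesic contractions between spheres are cell-like \cite{St,DJ}. This section proves a version for arbitrary metrics, away from a set of codimension four.

\subsection{Fibers}
Let $X$ be a CAT(0) homology $n$-manifold and $p\in X\cup\partial X$. The \emph{contraction} $g_s\colon X\to X$ moves each point a distance $s$ towards $p$, stopping at $p$. These maps are proper and $1$-Lipschitz, and $g_sg_t=g_{s+t}$. By a \emph{fiber} of $X$ we mean a set
\[g_s^{-1}(x)=\{z:\ x\in[p,z],\ d(x,z)=s\},\qquad x\ne p.\]
It does not change if $p$ is replaced by another point of $(x,p)$. The next lemma is due to Thurston \cite[Corollary 2.10]{Th}.

\begin{lem}\label{acyclic}
Every fiber has the \v Cech cohomology of a point.
\end{lem}
\begin{proof}
We may assume $p\in X$. Let $B$ be the open ball about $p$ of radius $d(p,x)+s$, and let $A=\{z\in\overline B: x\in[p,z]\}$. Both $B$ and $B\setminus A$ are star-shaped about $p$, so duality gives $H_c^*(A\cap B)\cong H_{n-*}(B,B\setminus A)=0$. The fiber $A\setminus B$ thus has the cohomology of $A$, which is star-shaped about $x$.
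\end{proof}

A compact connected set in an ANR is $UV^1$ if each neighborhood contains a smaller one whose loops contract in the first. This does not depend on the ambient ANR \cite{La}. We say that $X$ has \emph{simple fibers} if all its fibers are $UV^1$.

This holds when $n=3$, because an acyclic continuum in a $2$-sphere is an intersection of nested discs. A fiber of $\R^k\times Y$ is a point or a copy of a fiber of $Y$, and all fibers of $Y$ occur. So $\R^k\times Y$ has simple fibers if and only if $Y$ does.

\subsection{Lifting $2$-complexes}
Fix $t>0$. The \emph{shadow} of a set $A$ is $\bigcup_{0\le s\le t}g_s^{-1}(A)$.

\begin{lem}\label{lift}
Let $O\subset X\setminus\{p\}$ be an open set such that all blow-ups at points of $O$ have simple fibers.
\begin{enumerate}
\item[(a)] Let $K$ be a finite $2$-complex and $f\colon K\to X$ a map whose image has its shadow in $O$. Let $h\colon K_0\to X$ be defined on a subcomplex, with $g_th=f|_{K_0}$. For every $\epsilon>0$, $h$ extends to $K$ so that $d(g_th,f)\le\epsilon$ and $g_sh(K)\subset O$ for $0\le s\le t$.
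\item[(b)] If a simply connected open set $\Omega$ has its shadow in $O$, then $g_t^{-1}(\Omega)$ is simply connected. If a point $x$ has its shadow in $O$, then $g_t^{-1}(x)$ is $UV^1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Q$ be the shadow of the closed $\epsilon$-neighborhood of $f(K)$. It is compact, and after decreasing $\epsilon$ it lies in $O$. Put $\kappa=\epsilon/2t$. We claim that for all small $\eta$ and all $x\in Q$,
\begin{equation}\label{step}
\text{$g_\eta^{-1}(x)$ has a neighborhood whose loops contract in $g_\eta^{-1}(B(x,\kappa\eta))$.}
\end{equation}
Suppose that this fails for $x_i\in Q$ and $\eta_i\to0$. Along a subsequence $(\eta_i^{-1}X,x_i)$ converges to a blow-up $(T,x_\infty)$ at a point of $Q$, and $g_{\eta_i}$ converges to the time one contraction $g$ towards a point of $\partial T$. The fiber $\Phi=g^{-1}(x_\infty)$ is $UV^1$, so for some $\rho>0$ the loops in its $3\rho$-neighborhood contract in $g^{-1}(B(x_\infty,\kappa/2))$. Every limit of points of $g_{\eta_i}^{-1}(x_i)$ lies in $\Phi$. Hence for large $i$ any loop in the $\rho\eta_i$-neighborhood of $g_{\eta_i}^{-1}(x_i)$ transfers into the $3\rho$-neighborhood of $\Phi$. Contract it there and transfer the disc back. This gives (\ref{step}) for $x_i$, a contradiction.

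Take a small $\eta=t/m$. We construct maps $f_0=f,f_1,\dots,f_m$ with
\[f_j|_{K_0}=g_{t-j\eta}h,\qquad d(g_\eta f_{j+1},f_j)\le2\kappa\eta .\]
Since contractions are $1$-Lipschitz, this gives $d(g_{j\eta}f_j,f)\le 2\kappa j\eta\le\epsilon$, so $f_j(K)\subset Q$.

Suppose $f_j$ is given. Cover $f_j(K)$ by balls $B(x,\rho_x)$, with $x\in f_j(K)$ and $\rho_x<\kappa\eta$, whose preimages lie in the neighborhoods of (\ref{step}). Subdivide $K$ finely and lift the vertices outside $K_0$. The map $g_\eta$ is proper and onto with connected fibers, so preimages of open balls are path connected. We can therefore join the lifted vertices so that the boundary of each triangle lies in the preimage of a ball $B(x,\rho_x)$ containing the $f_j$-image of that triangle. Fill in the triangles by (\ref{step}). This defines $f_{j+1}$, and $f_m$ is the extension required in (a).

For (b), the set $g_t^{-1}(\Omega)$ is connected. Given a loop $h$ in it, contract $g_th$ in $\Omega$ and apply (a) to this disc with $\epsilon$ small. The last claim follows by taking for $\Omega$ small balls about $x$.
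\end{proof}

\subsection{Regular points}
Assume $n\ge5$. A point $x\in X$ is \emph{regular} if $\Sigma$ is simply connected whenever $\R^j\times C(\Sigma)$, with $j\le n-3$, is a blow-up at $x$.

\begin{lem}\label{regopen}
If the tangent cone at $x$ has a factor $\R^{n-3}$, then all points near $x$ are regular.
\end{lem}
\begin{proof}
Otherwise there are blow-ups $\R^j\times C(\Sigma_i)$ at points $x_i\to x$, with $j\le n-3$ fixed and $\pi_1(\Sigma_i)\ne1$. A subsequence converges to a blow-up $\R^j\times C(\Sigma)$ at $x$, with $\Sigma_i\to\Sigma$. It has a factor $\R^{n-3}$ by Lemma \ref{split}. If $j<n-3$, then $\Sigma$ is the suspension of a connected space. If $j=n-3$, it is a $2$-sphere. So $\Sigma$ is simply connected, and by transfer so is $\Sigma_i$ for large $i$, a contradiction.
\end{proof}

\begin{prop}\label{simple}
Every blow-up at a regular point $x$ has simple fibers.
\end{prop}
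\begin{proof}
We use a dimension reduction in the manner of Federer. We show by descending induction on $k$ that every blow-up at $x$ of the form $\R^k\times Y$ has simple fibers. For $k=n-3$ this holds because $\dim Y=3$. Let $k\le n-4$.

\emph{Step 1: $Y=C(\Sigma)$ is a cone, with apex $a$.} Blow-ups of $Y$ at points other than $a$ have a factor $\R$ by Lemma \ref{split}, so they have simple fibers by induction. By Lemma \ref{lift}(b), the fiber over $y$ of a contraction towards $p\in Y$ is $UV^1$ unless $y\in(p,a]$.

In that case let $v\in\Sigma$ be the direction of $p$, and let $\theta$ be the distance from $v$ in $\Sigma$. A point with $0<\theta<\pi$ is joined to $p$ within a flat sector, by a segment that misses $(p,a]$. The fiber is therefore a point or a copy of the set $\{\theta=\pi\}$ of antipodes of $v$. It suffices to show that its neighborhoods $\{\theta>\alpha\}\subset\Sigma$, for $0<\alpha<\pi$, are simply connected.

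The punctured ball $\{0<\theta<\pi\}$ contracts radially into small punctured balls about $v$. Hence it is homotopy equivalent to the space of directions $\Sigma_v\Sigma$ \cite[Lemma 2.1]{LN2}. This is simply connected, because $\R^{k+1}\times C(\Sigma_v\Sigma)$ is a tangent cone of $\R^k\times Y$ and $x$ is regular.

Now use the contraction $g_s$ of $Y$ towards the end of the ray $v$. Write $r=d(a,\cdot)$, $u=r\cos\theta$ and $\rho=r\sin\theta$. The set $\{\rho=0\}$ is invariant, and on $\{\rho>0\}$ the map $g_s$ fixes $\rho$ and adds $s$ to $u$. The open sets
\[\Omega_c=\{\rho>0,\ u-\rho\cot\alpha<c\}=\{\rho>0,\ r\sin(\alpha-\theta)<c\sin\alpha\}\]
thus have shadows missing $a$, and $g_1^{-1}(\Omega_1)=\Omega_0$. The set $\Omega_1$ is homotopy equivalent to $\{0<\theta<\pi\}$, and $\Omega_0$ to the annulus $\{\alpha<\theta<\pi\}$. By Lemma \ref{lift}(b) this annulus is simply connected.

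Finally $\Sigma$ is the union of $\{\theta>\alpha\}$ and the contractible ball $\{\theta<\pi\}$, which meet in the annulus. Van Kampen's theorem gives $\pi_1(\{\theta>\alpha\})=\pi_1(\Sigma)$, and this is trivial by regularity.

\emph{Step 2: $Y$ is arbitrary.} Let $Y'=\lim(\lambda_iY,y_i)$ be a blow-up at $y\in Y$. If $\lambda_id(y_i,y)$ is bounded along a subsequence, then $Y'$ is the tangent cone at $y$ and Step 1 applies to $\R^k\times Y'$. Otherwise rescale $Y$ by $1/d(y_i,y)$. The points $y_i$ then subconverge to a point of the tangent cone other than the apex. By Lemma \ref{split}, $Y'$ has a factor $\R$, and the induction hypothesis applies. So all blow-ups of $Y$ have simple fibers, and by Lemma \ref{lift}(b) so does $Y$.
\end{proof}

\section{Necessary conditions for CAT(0) metrics}

In this section $M$ is a CAT(0) $n$-manifold with $n\ge5$. Fix $o\in M$ and put $U_r=\{y: d(o,y)>r\}$. We derive Theorem \ref{A} from the following statement.

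\begin{thm}\label{Z}
There is a closed set $Z\subset M$ of Hausdorff dimension at most $n-4$ such that:
\begin{enumerate}
\item for every connected open $U\subset M$, the map $\pi_1(U\setminus Z)\to\pi_1(U)$ is onto with locally perfect kernel;
\item for every $r>0$, the pair $(M\setminus Z,U_r\setminus Z)$ is $2$-connected.
\end{enumerate}
\end{thm}

\subsection{Complements of graphs}

\begin{lem}\label{graph}
Let $A$ be a $k$-graph with $\HH^{n-2}(A)=0$ or $k\le n-3$. Each point of $A$ has arbitrarily small connected open neighborhoods $V$ such that $\pi_1(V\setminus A)$ is locally perfect, and trivial if $k\geq n-3$.
\end{lem}
\begin{proof}
The set $A$ is thin. Let $F$ be a strainer map which is injective on $A$, and take $V$ as in (S3). The base $W=F(V)$ is contractible. Put $E=F(A)\cap W$. If $k\ge n-2$, then $\HH^{n-2}(E)=0$ because $F$ is Lipschitz. A \emph{chart} will be an open subset of $V\setminus A$ as in (S3).

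\emph{Case $k=n$.} Here $F\colon V\to W$ is a homeomorphism. Almost every translate of a polyhedral disc in $\R^n$ misses $E$, so $W\setminus E$ is simply connected.

\emph{Case $k=n-1$.} The set $E$ is thin in $W$. Since the fibers have dimension one, $F^{-1}(E)$ is thin in $V$. Hence the group $\pi_1(V\setminus F^{-1}(E))\cong\pi_1(W\setminus E)$ maps onto $\pi_1(V\setminus A)$. Each fiber has a point outside $A$, so the images $F(V')$ of the charts cover $W$. By Lemma \ref{thin}(a), $\pi_1(W\setminus E)$ is normally generated by loops in the sets $F(V')\setminus E$. Such a loop lifts to $V'$ and contracts there.

\emph{Case $k\le n-2$.} The fibers of $V\setminus A\to W$ have the form $\Pi$ or $\Pi\setminus\{a\}$, with $\Pi$ a contractible homology manifold of dimension at least two. They are connected. By homotopy lifting in $V$, a path or loop in one of them can be deformed slightly into every nearby fiber.

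We claim that their fundamental groups normally generate $\pi_1(V\setminus A)$. Let $\Delta$ be the quotient by the normal subgroup they generate, and choose a lift of each chart to the corresponding connected $\Delta$-covering. For charts $V',V''$ and $w\in F(V')\cap F(V'')$, a path from $V'$ to $V''$ in the fiber over $w$ determines an element of $\Delta$. It does not depend on the path, and it is locally constant in $w$ because paths deform. These elements form a cocycle. They define a $\Delta$-covering of $W$ whose pull-back is the given covering. As $W$ is simply connected, $\Delta=1$.

If $k=n-2$, then $E$ is nowhere dense. A loop in a fiber can then be deformed into a fiber missing $A$, where it contracts.

Let $k\le n-3$. By (S4) and (S3), the distance from $a$ is a proper fibration on a small punctured ball of $\Pi$ about $a$. Its fiber $L$ is a compact, locally contractible homology manifold of dimension $n-k-1\ge2$. It has the homology of a sphere, as the ball is contractible and $\Pi$ is a homology manifold. So $\pi_1(L)$ is finitely generated and perfect, and $L$ is a $2$-sphere if $k=n-3$. By van Kampen's theorem $\pi_1(L)$ normally generates $\pi_1(\Pi\setminus\{a\})$. Together with the claim this proves the lemma.
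\end{proof}

\subsection{The singular set}
\begin{proof}[Proof of Theorem \ref{Z}]
Take $M'$ from Lemma \ref{strata}. Let $M\setminus Z$ be the open set of points of $M'\setminus\{o\}$ that have a neighborhood of regular points. By Lemma \ref{regopen}, $Z\subset\{o\}\cup(M\setminus M_{n-3,0})$. So $Z$ has Hausdorff dimension at most $n-4$ and is covered by countably many $k$-graphs with $k\le n-4$.

(1) Surjectivity is Lemma \ref{thin}(a). Call an open set \emph{good} if the statement holds for all its connected open subsets. By Lemma \ref{thin}(a) the union $O$ of all good sets is good. It contains $M\setminus Z$.

Suppose that $Z'=M\setminus O$ is not empty. By Baire's theorem there is an open set $\Omega$ meeting $Z'$ such that $Z'\cap\Omega$ lies in one of the graphs $A$. Let $U\subset\Omega$ be connected and open. Apply Lemma \ref{graph} to the graph $A\cap Z'$ and use Lemma \ref{thin}(a): the kernel of $\pi_1(U\setminus Z')\to\pi_1(U)$ is locally perfect. So is the kernel of $\pi_1(U\setminus Z)\to\pi_1(U\setminus Z')$, because $U\setminus Z'\subset O$. Locally perfect groups are closed under extensions, so $\Omega$ is good. This contradicts $\Omega\cap Z'\ne\emptyset$.

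(2) Let $Z^*$ be the union of the segments $[o,z]$, $z\in Z$. It is a locally Lipschitz image of $Z\times[0,1]$, so it is $\sigma$-compact and $\HH^{n-2}(Z^*)=0$. By Lemma \ref{strata}, $Z^*\setminus Z$ is covered by countably many $k$-graphs $A\subset Z^*$ with $k\ge n-3$.

Consider a map $f\colon(D,\partial D)\to(M\setminus Z,U_r\setminus Z)$ of a disc of dimension at most two. By Lemmas \ref{graph} and \ref{thin}(b), the maps avoiding one such $A$ are open and dense in the complete space $C(D,M)$. By Baire's theorem we may assume, after a small homotopy, that $f$ avoids $Z^*$.

For the contraction towards $o$ and $t=r+1$, the shadow of $f(D)$ now lies in $M\setminus Z$. By Proposition \ref{simple} we can apply Lemma \ref{lift}(a) with $O=M\setminus Z$. We get a map $h$ with $g_th$ close to $f$ and with $g_sh(D)\subset M\setminus Z$ for $s\le t$. Deform $f$ to $g_th$ along short geodesics, and then to $h$ through the maps $g_{t-s}h$. The second homotopy increases the distance from $o$ by $t$. Thus the boundary stays in $U_r\setminus Z$, and $h(D)\subset U_r\setminus Z$.
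\end{proof}

\subsection{CAT(0) metrics force admissibility}
Use as base ray a prolongation of $[o,x]$ beyond a point $x\notin Z^*$; it misses $Z$. Put $G=\pi_1(M\setminus Z)$. By Theorem \ref{Z}, $G$ is locally perfect, each $U_r$ is connected, and
\[\pi_1(U_r\setminus Z)=G,\qquad \pi_1(U_r)=G/N(r),\]
where the $N(r)$ form a decreasing family of locally perfect normal subgroups.

If $U\subset M$ is connected and open and $\Gamma$ is a quotient of $\pi_1(U)$, Alexander duality in the $\Gamma$-cover gives
\begin{equation}\label{dual}
H_k(U,U\setminus Z;\Z\Gamma)=0\qquad(k\le3),
\end{equation}
since $\dim Z\le n-4$. In particular $H_2(M\setminus Z)=0$, and so $H_2(G)=0$.

The groups $G/N(r)$ are not obviously finitely presented, so we interpolate, as in \cite[Lemma 5]{Gu}. The inclusion $U_{r+1}\subset U_r$ is homotopic to the radial projection onto a compact sphere. Hence it factors up to homotopy through a finite connected complex $K_r$. In particular every $G/N(r)$ is finitely generated.

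Adding finitely many relations to $\pi_1(K_r)$, we express its generators by elements coming from $G/N(r+1)$, without losing the map to $G/N(r)$. This yields a finitely presented group $\Gamma'$ and surjections $G/N(r+1)\to\Gamma'\to G/N(r)$. The kernel of the first is normally generated by finitely many elements, which come from a finitely generated perfect subgroup $P\subset N(r)$. The normal subgroup $N=N(r+1)\nc{P}$ is locally perfect and lies between $N(r+1)$ and $N(r)$. The group $\Gamma=G/N=\Gamma'/\nc{P}$ is finitely presented.

We check (b) for this $N$. Put $U=U_{r+1}$, and take all coefficients in $\Z\Gamma$, which is a local system on $U$. The cellular chain complex of the $2$-skeleton of $K_{r+1}$ is free and finitely generated. By (\ref{dual}), its map to the singular chains of $U$ is chain homotopic to a map into the chains of $U\setminus Z$. That map involves only finitely many singular simplices. So there is a finite connected complex $K\to U\setminus Z$ such that the image of $H_2(K)$ in $H_2(U)$ contains the image of $H_2(K_{r+1})$, and hence that of $H_2(U_{r+2}\setminus Z)$.

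By (\ref{dual}), $H_2(U\setminus Z)\to H_2(U)$ is injective, so the same inclusion of images holds in $H_2(U\setminus Z)$. Finally $H_2(U_{r+2}\setminus Z)\to H_2(G)$ is onto, since $\pi_1(U_{r+2}\setminus Z)=G$. Thus (b) holds with $E=\pi_1(K)$. Letting $r$ run through the large integers, we see that $\pi_1(\varepsilon(M))$ is admissible.

\subsection{End of the proof of Theorem \ref{A}}
Radial projection shows that $M$ is inward tame. The visual boundary gives a $\mathcal Z$-compactification of the product of $M$ with the Hilbert cube. By \cite{CS}, the Wall obstruction $\sigma_\infty(M)$ and $\tau_\infty(M)$ therefore vanish.

Let $n\ge6$. By \cite{GT}, a one-ended inward tame open $n$-manifold with perfectly semistable fundamental group at infinity and $\sigma_\infty=0$ is pseudo-collarable. By \cite[\S5]{AF}, a contractible pseudo-collarable $n$-manifold which is strongly perfectly semistable and has $\tau_\infty=0$ is topologically collapsible. \qed

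\section{CAT(0) metrics from admissible sequences}

In Theorem \ref{B}, (3) implies (2) trivially, and (2) implies (1) by Theorem \ref{A}. We prove that (1) implies (3). Fix $G$, $N_i$ and $E_i$ as in Definition \ref{adm}, and put $m=n-1\geq5$. We build a collapsible polyhedron whose non-PL points form a graph, an idea suggested by the arc spines used in \cite{AG}. The metric then comes from the following result.

\begin{prop}[{\cite[Theorem 2]{AF}, \cite[Corollary 2]{AF2}}]\label{cube}
A finite dimensional, locally finite, collapsible simplicial complex is PL homeomorphic to a CAT(0) cube complex.
\end{prop}

\subsection{The algebraic step}
A \emph{stage of level $i$} consists of a finitely presented group $\pi$, a balanced perfect group $Q$ and homomorphisms $Q\to\pi\xrightarrow{\varphi}G$ such that
\begin{enumerate}
\item[(i)] $\varphi$ induces an isomorphism $\pi/\nc{Q}\to G/N_i$;
\item[(ii)] $H_2(\pi;\Z[G/N_i])\to H_2(G;\Z[G/N_i])$ is onto.
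\end{enumerate}
The trivial groups form a stage of level $0$, because $H_2(G)=0$.

Suppose we are given balanced perfect groups $C_0,C_1$ with homomorphisms to $N_i$, and a finite set $I\subset\pi$ containing $1$. Put $J=Q*C_0*C_1$. Let $P_I$ be the free product of copies $J_\gamma$ of $J$, for $\gamma\in I$, and define
\[\iota\colon P_I\to\pi*C_0*C_1,\qquad \iota(x)=\gamma x\gamma^{-1}\quad(x\in J_\gamma).\]

\begin{lem}\label{alg}
Given a stage of level $i$, one can choose $C_0,C_1,I$ and a surjection $q\colon P_I\to P$ onto a finitely presented superperfect group so that the map to $G$ descends to
\[\pi'=(\pi*C_0*C_1)/\nc{\iota(\ker q)},\]
and $C_1\to\pi'\to G$ is a stage of level $i+1$.
\end{lem}
\begin{proof}
Write $N=N_i$ and $N'=N_{i+1}$. Since $N$ is locally perfect and $G/N'$ is finitely generated, we can choose $C_0\to N$ so that $\pi*C_0\to G/N'$ is onto. Choose a possibly infinite free product $C_\infty$ of balanced perfect groups with a surjection onto $N'$. We obtain a surjection $\varphi\colon\pi_\infty=\pi*C_0*C_\infty\to G$.

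Let $P_\infty$ be the free product of copies of $Q*C_0*C_\infty$ indexed by all $\gamma\in\pi$. Define $\iota\colon P_\infty\to\pi_\infty$ as above. Its image is the normal closure of $Q*C_0*C_\infty$, which by (i) is $L=\varphi^{-1}(N)$. As $P_\infty$ is superperfect, $\iota$ lifts to a surjection $P_\infty\to\widetilde L$. Let $\psi$ be its composite with $\widetilde L\to\widetilde N$; it is onto. We claim that
\begin{equation}\label{ker}
\iota(\ker\psi)=\ker\varphi .
\end{equation}
One inclusion is clear. Conversely, lift $x\in\ker\varphi$ to $\widetilde L$. The image of the lift in $\widetilde N$ lies in $H_2(N)$. By (ii) and Shapiro's lemma $H_2(L)\to H_2(N)$ is onto, so the lift can be chosen with trivial image. Any preimage of it in $P_\infty$ lies in $\ker\psi$.

We next list finitely many elements of $\ker\varphi$. For each $y$ in a finite set of normal generators of $\ker(\pi*C_0\to G/N')$, take $yc^{-1}$, where $c\in C_\infty$ and $\varphi(c)=\varphi(y)$. Also lift the images of the generators of $E_{i+1}$ to $\pi_\infty$, and take the relators of $E_{i+1}$ evaluated on these lifts. By (\ref{ker}) the listed elements have the form $\iota(w_1),\dots,\iota(w_l)$, with $w_j\in\ker\psi$.

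Let $C_1$ range over the finite subproducts of $C_\infty$, and $I$ over the finite subsets of $\pi$ containing $1$. The group $\widetilde N$ is the direct limit of the quotients of the groups $P_I$ by finitely many elements of $\ker\psi$. Choose one such quotient $P'$ in which the $w_j$ are defined and trivial, with $C_1$ large enough for all the elements chosen above. The group $H_2(P')$ is finitely generated and $H_2(\widetilde N)=0$. So $H_2(P')$ dies in a later quotient $P''$, and we fix $C_1$ and $I$ to be those of $P''$.

Put $P=\widetilde{P''}$. The map $P_I\to P''$ lifts to a surjection $q\colon P_I\to P$. The map $P'\to P''$ lifts to $P$ as well, so $q(w_j)=1$ by uniqueness of lifts. Since $\ker q\subset\ker\psi$, the map $\varphi$ descends to $\pi'$.

The group $\pi'/\nc{C_1}$ is a quotient of $\pi*C_0$ in which every $y$ dies, and it maps to $G/N'$. This gives (i). The map $E_{i+1}\to G$ factors through $\pi'$, which gives (ii).
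\end{proof}

\subsection{The geometric step}
Manifolds in this subsection are smooth, with corners rounded, and are triangulated when we form cones. If $R$ is a regular neighborhood of a $2$-complex in an $m$-manifold, then $\pi_1(\partial R)=\pi_1(R)$ by general position. If the complex is acyclic, $\partial R$ is a homology sphere. The next lemma is Kervaire's construction \cite{Ke}.

\begin{lem}\label{kerv}
Let $B_0$ be a compact acyclic $m$-manifold and $\pi_1(B_0)\to P$ a surjection onto a finitely presented superperfect group. Surgeries in the interior turn $B_0$ into an acyclic manifold $B$ with $\pi_1(B)=P$.
\end{lem}
\begin{proof}
Attach $2$-handles to $B_0\times[0,1]$ along normal generators of the kernel, keeping the trace spin. The new end has fundamental group $P$, and its second homology maps onto that of the trace, which is free on the handles. As $H_2(P)=0$ and $m\ge5$, a basis is represented by disjoint $2$-spheres in the new end, with trivial normal bundles. Attach $3$-handles along them. The trace is now acyclic, so its new end $B$ is acyclic by duality. The last surgeries do not change $\pi_1$.
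\end{proof}

A stage is \emph{realized} by a pair $(S,R)$ if $S$ is a homology $m$-sphere, $R\subset S$ is a regular neighborhood of an acyclic $2$-complex, and $\pi_1(R)\to\pi_1(S)$ is the map $Q\to\pi$. We put $X=S\setminus\inte R$ and $T=X\cup\cone(\partial R)$. Then $\pi_1(X)=\pi$ and $\pi_1(T)=G/N_i$. Level $0$ is realized by a ball in $S^m$.

Given $(S,R)$, we realize the stage provided by Lemma \ref{alg}. Let $R_J\subset\R^m$ be a regular neighborhood of an acyclic $2$-complex with group $J$. Put $\Sigma=\partial R_J$ and fix a disc $D^{m-1}\subset\Sigma$. Choose disjoint properly embedded arcs $\alpha_\gamma\subset X$, for $\gamma\in I$, which represent $\gamma$ when closed up near the base point on $\partial R$. Choose disjoint tubes $\alpha_\gamma\times D^{m-1}$ around them.

Let $X'$ be obtained from $X$ by replacing each tube with $\alpha_\gamma\times(\Sigma\setminus\inte D^{m-1})$. Let $B_0$ be obtained from $R$ by gluing on $\partial\alpha_\gamma\times R_J$ along $\partial\alpha_\gamma\times D^{m-1}$, for all $\gamma$. Then $B_0$ is acyclic, $\partial B_0=\partial X'$ and $\pi_1(\partial B_0)=\pi_1(B_0)$. The union $X'\cup B_0$ is the connected sum of $S$ with copies of $\partial([0,1]\times R_J)$, so it is a homology sphere. We have
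\[\pi_1(X')=\pi_1(X'\cup B_0)=\pi*\mathop{\ast}_{\gamma\in I}J_\gamma^-,\qquad \pi_1(B_0)=Q*\mathop{\ast}_{\gamma\in I}(J_\gamma^-*J_\gamma^+),\]
where $J_\gamma^\pm$ are the copies of $J$ at the two ends of $\alpha_\gamma$. With a suitable orientation of the arcs, the inclusion sends $J_\gamma^+$ to $\gamma J_\gamma^-\gamma^{-1}$.

Map $\pi_1(B_0)$ onto $P_I$ by sending $Q$ and every $J^-_\gamma$ to $J_1$ in the obvious way, and $J_\gamma^+$ to $J_\gamma$. Killing the kernel of this map turns $\pi_1(X')$ into $\pi*C_0*C_1$, and the induced map from $P_I$ is $\iota$. Now compose with $q$ and apply Lemma \ref{kerv}. We get an acyclic manifold $B$ such that
\[S'=X'\cup B\]
is a homology sphere with $\pi_1(S')=\pi'$, and $\pi_1(\partial B)\to\pi_1(B)=P$ is onto. Embed an acyclic $2$-complex in $\inte B$ so as to induce $C_1\subset J_1\to P$, and let $R'$ be a regular neighborhood of it. Then $(S',R')$ realizes the next stage. Its associated space is
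\[T'=X'\cup\widehat B,\qquad\text{where}\quad \widehat B=(B\setminus\inte R')\cup\cone(\partial R').\]

We join $T$ to $T'$ by a compact polyhedron $W$. Start with $T\times[0,1]$, and attach $\alpha_\gamma\times\cone(\Sigma)$ to its top along each tube $\alpha_\gamma\times D^{m-1}$. The new top is $X'\cup\Theta$, where
\[\Theta=\cone(\partial R)\cup\bigcup_{\gamma\in I}\partial\alpha_\gamma\times\cone(\Sigma),\qquad\partial\Theta=\partial B .\]
Put $\Lambda=\Theta\cup\widehat B$ and attach $\cone(\Lambda)$ along $\Theta$. The result $W$ has top $T'$.

\begin{lem}\label{W}
The polyhedron $W$ collapses onto $T$, and $\Lambda$ is a simply connected homology $m$-sphere. The induced map $\pi_1(T')\to\pi_1(W)=\pi_1(T)$ is the projection $G/N_{i+1}\to G/N_i$.
\end{lem}
\begin{proof}
Each $\cone(\Sigma)$ collapses onto $D^{m-1}$, so $\Theta$ is collapsible and $\cone(\Lambda)$ collapses onto $\Theta$. Next collapse $\alpha_\gamma\times\cone(\Sigma)$ onto the tubes, and $T\times[0,1]$ onto $T$.

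The polyhedral homology manifold $\Lambda$ is the union of two acyclic pieces along a homology sphere. It is simply connected because $\Theta$ is contractible and $\pi_1(\partial B)\to\pi_1(\widehat B)$ is onto.

Join the old base point to the new one inside $B$. The group $\pi_1(T')$ is generated by the images of $\pi$ and $C_0$. Elements of $\pi$ are represented in $X$ away from the tubes, and go to their classes in $\pi_1(T)$. The group $C_0$ dies in $\alpha_1\times\cone(\Sigma)$, as it does in $G/N_i$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
By iteration we obtain polyhedra $W_i$ joining $T_i$ to $T_{i+1}$, with $T_0=S^m$. Let $M=D^n\cup W_0\cup W_1\cup\cdots$. The neighborhood of infinity $\bigcup_{j\ge i}W_j$ is homotopy equivalent to $T_i$. By Lemma \ref{W}, $\pi_1(\varepsilon(M))$ is the sequence $(G/N_i)$.

The polyhedron $M$ is a PL manifold outside a graph. This graph consists of the lines of cone points in the pieces $T_i\times[0,1]$ and $\alpha_\gamma\times\cone(\Sigma)$, and of the segments joining the apex of each $\cone(\Lambda)$ to the cone points in $\Lambda$. The link at such an apex is $\Lambda$. At any other point of the graph it is the suspension of a homology $(n-2)$-sphere. So $M$ is a polyhedral homology manifold of dimension at least five with simply connected vertex links. By the Cannon--Edwards theorem \cite{Ca,Ed} it is a topological manifold.

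Triangulate $M$ so that the $W_i$ are subcomplexes. A polyhedral collapse becomes simplicial after a stellar subdivision, and simplicial collapsibility is preserved by further stellar subdivisions \cite{Wh}, \cite[Chapter 3]{Ze}. Apply this successively to $D^n,W_0,W_1,\dots$. Each subdivision affects only the adjacent pieces, so the process converges to a collapsible triangulation of $M$. Proposition \ref{cube} completes the proof. \qed

\section{Pseudo-collarability is not sufficient}

We prove Theorem \ref{C} by constructing a strongly perfectly semistable sequence to which every finitely generated perfect group eventually maps trivially.

\subsection{Acyclic complexes with large cells}
Let $\sigma$ be the side length of the regular right-angled hyperbolic pentagon. The angle $\vartheta$ of the regular $\ell$-gon of side $\sigma$ satisfies $\sin(\vartheta/2)\cosh(\sigma/2)=\cos(\pi/\ell)$. For $\ell\ge5$ it is at least $\pi/2$ and bounded away from $\pi$, so the area tends to infinity with $\ell$. The next lemma is a variant of the Rips construction \cite{Ri}.

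\begin{lem}\label{rips}
Let $Y$ be a finite acyclic presentation complex and $\ell\ge5$. There is a finite acyclic presentation complex $Y'$ with an acyclic subcomplex $D$ such that $Y'/D\simeq Y$. It is locally CAT($-1$), its $2$-cells are regular polygons of side $\sigma$ with at least $\ell$ sides, and $\pi_1(Y')\neq1$.
\end{lem}
\begin{proof}
Fix $g\ge2$ with $4g+1\ge\ell$, and a large integer $b$. Let $D$ have generators $a_i$, $i\in\Z/b$, and relators
\[a_{i+1}\prod_{k=1}^g\,[a_{i+10^{2k-1}},a_{i+10^{2k}}],\qquad i\in\Z/b .\]
The exponent matrix is a permutation matrix, so $D$ is acyclic.

In the link of the vertex, a cyclic subword $xy$ of a relator gives an edge from $x^{-1}$ to $y$. The indices at the two ends of an edge differ, up to sign, by one of the numbers
\[9,\quad 90,\quad\dots,\quad9\cdot10^{2g-1},\quad10^{2g}-1 .\]
The pair of indices determines the relator and the commutator, or junction between factors, from which the edge comes. The three edges coming from one commutator are distinct. So the link has no loops or double edges. None of the listed numbers is a sum of two of them, as one sees by dividing by $9$ and comparing digit sums. For large $b$ the link therefore has no triangles.

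Insert pairs $xx^{-1}$ in the relators of $Y$ so that each has length at least $\ell$. Then replace each relator $x_1\cdots x_k$ by $x_1c_1x_2c_2\cdots x_kc_k$. Here the $c_j$, over all relators, are distinct generators of $D$ with indices $10^{2g},2\cdot10^{2g},3\cdot10^{2g},\dots$. For large $b$ no two of the vertices $c_j^{\pm1}$ are adjacent in the link of $D$. Let $Y'$ consist of $D$, the generators of $Y$ and these new relators. Then $Y'/D\simeq Y$, so $Y'$ is acyclic.

Each new edge of the link joins a letter of $Y$ to a vertex $c_j^{\pm1}$, and each $c_j^{\pm1}$ meets exactly one new edge. So the link still has girth at least four. All angles are at least $\pi/2$, hence $Y'$ is locally CAT($-1$) \cite[II.5]{BH}. The vertices $a_i$ and $a_i^{-1}$ are not adjacent, so the loop $a_i$ is a closed local geodesic and is not null-homotopic.
\end{proof}

Starting from a point $Y_0$, apply the lemma repeatedly with $\ell\to\infty$. We get acyclic complexes $Y_j$ and maps $Y_{j+1}\to Y_j$. Put $\Gamma_j=\pi_1(Y_j)$. Each map collapses an acyclic subcomplex, so it is an equivalence on homology with coefficients in $\Z\Gamma_j$. It induces a surjection $\Gamma_{j+1}\to\Gamma_j$ with locally perfect kernel. By \S\ref{groups} the sequence $(\Gamma_j)$ is strongly perfectly semistable.

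\begin{lem}\label{area}
If $P$ is finitely generated and perfect, then for all large $j$ every homomorphism $P\to\Gamma_j$ is trivial. The sequence $(\Gamma_j)$ is not admissible.
\end{lem}
\begin{proof}
We use an area estimate like that of Cooper \cite{Co}. We may assume that $P=\pi_1(K)$ for a finite simplicial $2$-complex $K$, with $t$ triangles. Realize a homomorphism by a map $K\to Y_j$ that is geodesic on the edges. By Reshetnyak's majorization theorem \cite{Re}, applied in the universal cover, each triangle can be mapped as a $1$-Lipschitz image of a hyperbolic triangle. The image of $K$ then has area at most $\pi t$.

For large $j$ every $2$-cell of $Y_j$ has area greater than $\pi t$, so the map misses an interior point of each cell. It is therefore homotopic into the $1$-skeleton. The homomorphism factors through a free group, and is trivial because $P$ is perfect.

If $(\Gamma_j)$ were admissible, there would be compatible homomorphisms $G\to\Gamma_j$ from a locally perfect group, with $G\to\Gamma_1$ onto. But $G\to\Gamma_1$ factors through every $\Gamma_j$, so it kills every finitely generated perfect subgroup. This contradicts $\Gamma_1\ne1$.
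\end{proof}

\subsection{Proof of Theorem \ref{C}}
Let $n\ge5$ and let $R_0\subset S^n$ be a ball about the point $Y_0$. Given a regular neighborhood $R_j$ of $Y_j$, embed $Y_{j+1}$ in $\inte R_j$ by general position, in the homotopy class of $Y_{j+1}\to Y_j$. Let $R_{j+1}\subset\inte R_j$ be a regular neighborhood of it. Put
\[M=S^n\setminus\bigcap_jR_j,\qquad M_j=S^n\setminus\inte R_j,\qquad W_j=R_j\setminus\inte R_{j+1}.\]
Each $M_j$ is acyclic by Alexander duality and simply connected by general position. So $M$ is contractible.

General position also gives $\pi_1(\partial R_j)=\pi_1(W_j)=\pi_1(R_j)=\Gamma_j$. By excision,
\[H_*(W_j,\partial R_{j+1};\Z\Gamma_j)=H_*(R_j,R_{j+1};\Z\Gamma_j)=0 .\]
Poincar\'e duality gives $H_*(W_j,\partial R_j;\Z\Gamma_j)=0$, so $\partial R_j\hookrightarrow W_j$ is a homotopy equivalence. Hence $M$ is pseudo-collarable and $\pi_1(\varepsilon(M))=(\Gamma_j)$. The groups $\Gamma_j$ are torsion-free and hyperbolic, so their Whitehead groups vanish \cite{BLR}. Thus $\tau_\infty(M)=0$.

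By Lemma \ref{area} and Theorem \ref{A}, $M$ has no complete CAT(0) metric. By Proposition \ref{cube} it has no collapsible triangulation.

Finally let $n\ge6$. The kernel of $\pi_1(\partial R_{j+1})\to\pi_1(W_j)$ is the normal closure of a finitely generated perfect group. By \cite[Theorem 5.2]{DT}, $W_j$ is then the union of the mapping cylinder of an acyclic map and an $h$-cobordism. The latter is a product, since $\mathrm{Wh}(\Gamma_j)=0$. So each $W_j$ is the mapping cylinder of an acyclic map $\partial R_{j+1}\to\partial R_j$. \qed

\end{document}
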